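\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{main}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Res}{Res}

\title{Exact differentials, minimal cohomology classes, and stable rationality of cyclic cubic threefolds}
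\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the minimal curve class on principally polarized abelian varieties by reduction to characteristic two. Engel, de Gaay Fortman and Schreieder recently used toric degenerations to prove that this class need not be algebraic. We give an obstruction of a different kind, in terms of the Hodge bundle of a complete family. As an application, we prove that the triple cover of $\PP^3$ branched along a very general cubic surface is not stably rational, which settles the remaining case among very general cyclic covers of $\PP^3$. We also show that the integral Hodge conjecture fails for some abelian varieties defined over fields of transcendence degree one over $\QQ$.
\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns curves on abelian varieties and their bearing on the stable rationality of cubic threefolds. To put the results in context, let $(A,\lambda)$ be a complex principally polarized abelian variety of dimension $g$, with theta divisor $\Theta$. Its \emph{minimal class}
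\begin{equation}\label{E:min}
\gamma_A=\frac{[\Theta]^{g-1}}{(g-1)!}\in H^{2g-2}(A,\ZZ)
\end{equation}
is an integral Hodge class. Clemens and Griffiths \cite{CG} proved that a smooth cubic threefold $X$ is irrational by showing that its intermediate Jacobian $J(X)$ is not a product of Jacobians; equivalently, $\gamma_{J(X)}$ is not the class of an effective cycle. Voisin \cite[Thm.~1.7]{Voisin} proved that $X$ has an integral Chow decomposition of the diagonal if and only if $\gamma_{J(X)}$ is algebraic. In particular, this class is algebraic if $X$ is stably rational, or even retract rational.

Recently Engel, de Gaay Fortman and Schreieder \cite{EGFS} showed that no odd multiple of \eqref{E:min} is algebraic when $A$ is very general of dimension $g\geq4$, or is the intermediate Jacobian of a very general cubic threefold. Thus the very general cubic threefold is not stably rational. Special cubics can behave differently. Voisin \cite[Thm.~4.5]{Voisin} found loci of codimension at most three in moduli on which the diagonal decomposes. Colliot-Th\'el\`ene \cite{CT} proved that it decomposes whenever the equation is a sum of forms in disjoint sets of at most three variables. Tschinkel and Zhang \cite{TZ} have constructed smooth cubic threefolds that are stably rational.

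Our main goal is to decide the case of the \emph{cyclic} cubic threefolds
\begin{equation}\label{E:cyclic}
X_f=\{x_4^3=f(x_0,x_1,x_2,x_3)\}\subseteq\PP^4,
\end{equation}
that is, the triple covers of $\PP^3$ branched along smooth cubic surfaces. These are the threefolds whose periods Allcock, Carlson and Toledo \cite{ACT} used to uniformize the moduli space of cubic surfaces. They are also the one case missing from the classification of very general cyclic covers of $\PP^3$ by stable rationality. Indeed, when the branch surface has degree two the cover is a quadric, and when it has degree at least four the cover is not stably rational; see Okada \cite{Okada} and the earlier work cited there. The method of \cite{EGFS} does not apply to \eqref{E:cyclic}. It requires a degeneration whose vanishing cycles form a regular matroid that is not cographic, and hence a limit of toric rank at least four. But $J(X_f)$ has multiplication by the Eisenstein integers with signature $(4,1)$, so all of its limits have toric rank at most two.

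We will use complete families in characteristic two, with no degenerate fibers at all. In this characteristic the Frobenius pull-back $\cK^{(2)}$ of a vector bundle $\cK$ is the subbundle of $\Sym^2\cK$ spanned by squares. Our obstruction is the following.

\begin{main}[Minimal classes and the Hodge bundle]\label{T:obstruction}
Let $T$ be a projective variety of positive dimension over $\overline{\FF}_2$, and let $\cA\to T$ be a principally polarized abelian scheme with Hodge bundle $\cE$. Let $\cK\subseteq\cE$ be a subbundle whose geometric generic fiber consists of locally exact forms. Suppose that an odd multiple of the minimal class is algebraic on the geometric generic fiber of $\cA$. Then, after pulling back to a finite cover of $T$:
\begin{enumerate}
\item The inclusion $\cK^{(2)}\to\cE^{(2)}$ extends to a homomorphism $\Sym^2\cK\to\cE^{(2)}$.
\item Assume in addition that $\cK$ has rank two and ample determinant, and lies in a direct summand $\cE'$ of $\cE$ such that $\cE'/\cK$ is a subbundle of a trivial bundle. Then $\cK$ is a direct sum of two line bundles.
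\end{enumerate}
\end{main}

We prove Theorem~\ref{T:obstruction} in \S\ref{S:Hodge}. The argument rests on the classical fact that, on a curve in characteristic two, the product of two exact differentials is the square of a differential. This fact underlies the canonical theta characteristic of \cite{MumTheta}. Taking such square roots on the components of a one-cycle produces the homomorphism in (1) at the generic point, and we show that it has no poles.

Differential forms in positive characteristic have been applied to rationality problems by Koll\'ar \cite{Kollar} and Totaro \cite{Totaro}, who work on a degeneration of the variety itself. The extension $\cK^{(2)}\subseteq\Sym^2\cK$ also appears, for another purpose, in Petrov's work on the de Rham complex \cite{Petrov}.

A first application concerns fields of definition. The examples of \cite{EGFS} are very general fibers of degenerations with one parameter for each element of a matroid; there are ten parameters both for abelian fourfolds and for cubic threefolds. We show that far fewer suffice.

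\begin{main}[Minimal classes over small fields]\label{T:small}
Let $L$ be an algebraically closed field of characteristic $0$ or $2$, of transcendence degree $d$ over its prime field. Assume that
\begin{enumerate}
\item $d\geq1$ and $g\geq8$, or
\item $d\geq2$ and $g\geq4$.
\end{enumerate}
Then there is a principally polarized abelian variety of dimension $g$ over $L$ on which no odd multiple of the minimal class is algebraic. In characteristic $2$ it can be taken to be supersingular.
\end{main}

Thus the integral Hodge conjecture for one-cycles fails for some complex abelian variety defined over a finite extension of $\QQ(t)$, for any given transcendental number $t$. Similarly, some abelian variety over a global field of characteristic two has a minimal class that is not geometrically algebraic. The proof, in \S\ref{S:Lagrangian}, uses families of the type introduced by Moret-Bailly \cite{MB} (see also \cite{LO}). Case (2) comes from Theorem~\ref{T:obstruction}, while case (1) needs a further identity satisfied by the square roots (Lemma~\ref{L:root}). Since we need a base of positive dimension, we obtain no example over a number field.

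We can now state our result on cubic threefolds.

\begin{main}[Cyclic cubic threefolds]\label{T:cyclic}
Let $f\in\CC[x_0,\dots,x_3]$ be a very general cubic form. Then no odd multiple of the minimal class of $J(X_f)$ is algebraic. Consequently $X_f$ has no integral decomposition of the diagonal, and is neither stably rational nor retract rational.

Moreover, every algebraically closed subfield of $\CC$ of transcendence degree two over $\QQ$ contains the coefficients of a smooth cubic form $f$ for which these conclusions hold.
\end{main}

It follows that a very general cyclic cover of $\PP^3$ of degree at least two is stably rational only if it is a quadric. It also follows that the bound of three variables in Colliot-Th\'el\`ene's theorem is sharp.

Theorem~\ref{T:cyclic} is established in \S\ref{S:cyclic}. We construct a family of supersingular abelian fivefolds of signature $(4,1)$, indexed by the lines on the Fermat cubic threefold in characteristic two. This is the analogue at the prime $2$ of a family of Vollaard and Wedhorn \cite{VW}. The bundle $\cK$ is the dual of the tautological bundle on the Fano surface of lines. It is globally generated and satisfies $c_1^2-2c_2=45-54<0$, so it cannot split on any finite cover. We then lift to characteristic zero, where the general abelian fivefold of this type is some $J(X_f)$. None of our proofs uses \cite{EGFS}.

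\subsection*{Outline}
Part~\ref{P:one} sets up the obstruction. We treat specialization and lifting in \S\ref{S:prelim} and square roots of differentials in \S\ref{S:curves}, and prove Theorem~\ref{T:obstruction} in \S\ref{S:Hodge}. Part~\ref{P:two} contains the supersingular families and the proofs of Theorems~\ref{T:small} and~\ref{T:cyclic}. Standard facts on polarizations and Dieudonn\'e modules are collected in the appendix.

\subsection*{Conventions}
We write $k=\overline{\FF}_2$, and $\zeta$ for a primitive cube root of unity in $\CC$. Varieties are integral. A \emph{finite cover} is a finite surjective morphism of varieties, possibly inseparable. For a local section $s$ of a vector bundle in characteristic two, $s^{(2)}$ is the induced section of its Frobenius pull-back. For an abelian scheme $p:\cA\to T$ we set
\[
\cE=p_*\Omega^1_{\cA/T},\qquad \cF=R^1p_*\cO_\cA .
\]
All fields have characteristic $0$ or $2$, and cycle classes are taken in $\ell$-adic cohomology for a fixed odd prime $\ell$. A class is \emph{algebraic} if it is the class of a cycle with coefficients in $\ZZ$. For multiples of \eqref{E:min} over $\CC$, this agrees with the notion in Betti cohomology.

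\part{Minimal cohomology classes and exact differentials}\label{P:one}

\section{Preliminaries on minimal cohomology classes}\label{S:prelim}

For a principally polarized abelian variety $(A,\lambda)$ over an algebraically closed field, we consider the condition
\begin{equation}\label{E:star}\tag{$\ast$}
\text{there are a one-cycle $Z$ on $A$ and an odd integer $m$ with } [Z]=m\gamma_A .
\end{equation}

\subsection{Specialization}
The following properties are well known.

\begin{lem}\label{L:spec}
\leavevmode
\begin{enumerate}
\item Condition \eqref{E:star} is invariant under extension of algebraically closed fields.
\item For a principally polarized abelian scheme over a discrete valuation ring, \eqref{E:star} for the geometric generic fiber implies \eqref{E:star} for the geometric special fiber.
\item If a product of principally polarized abelian varieties satisfies \eqref{E:star}, so does each factor.
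\item In a family over a complex variety, the fibers satisfying \eqref{E:star} are parameterized by a countable union of closed subvarieties.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), spread out a cycle and restrict it to a closed point. Statement (2) is the compatibility of cycle classes with specialization \cite[\S20.3]{Fulton}. For (3), the projection to a factor pushes the minimal class forward to the minimal class. For (4), fix integers $n_1,\dots,n_r,m$. The condition $\sum n_j[C_j]=m\gamma$ on $r$-tuples of curves is open and closed in the $r$-fold fiber product of the relative Hilbert scheme. This product has countably many components, each proper over the base.
\end{proof}

\subsection{Lifting to characteristic zero}
Let $O=\ZZ_{(2)}[\zeta]$. This is a discrete valuation ring with uniformizer $2$.

\begin{lem}[Lifting]\label{L:lift}
Let $\cM$ be a smooth Deligne--Mumford stack over $O$ carrying a principally polarized abelian scheme, and let $\cU$ be a dense open substack of its generic fiber. Suppose that \eqref{E:star} fails at a point of $\cM$ with values in an algebraically closed field of transcendence degree $d<\infty$ over $\FF_2$. Then, for every algebraically closed extension $L$ of $\QQ(\zeta)$ of transcendence degree at least $d$, condition \eqref{E:star} fails at some $L$-point of $\cU$.
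\end{lem}

\begin{proof}
Passing to an \'etale chart, we may assume that $\cM$ is a scheme. Let $R$ be its local ring at the image $x$ of the given point. By smoothness, $R$ has a regular system of parameters $2,u_1,\dots,u_r$, and its completion is $C[\![u_1,\dots,u_r]\!]$ for a Cohen ring $C$. Choose $h\in R$ nonzero such that $\Spec R[1/h]$ maps to $\cU$.

A nonzero power series in one variable over $C$ has finitely many zeros in $2C$, by Weierstrass preparation. By induction on $r$, there are therefore integers $a_i$ with $h(2a_1,\dots,2a_r)\neq0$. The ring
\[
R'=R/(u_1-2a_1,\dots,u_r-2a_r)
\]
is a discrete valuation ring with uniformizer $2$ and residue field $\kappa(x)$, and its generic point lies in $\cU$. By the dimension formula, its fraction field has the same transcendence degree over $\QQ$ as $\kappa(x)$ has over $\FF_2$. Hence this field embeds in $L$ over $\QQ(\zeta)$. We conclude with Lemma~\ref{L:spec}(1) and (2).
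\end{proof}

\section{Exact differentials in characteristic two}\label{S:curves}

In this section $K$ is an algebraically closed field of characteristic two.

\subsection{Exact forms}
Let $X$ be a smooth projective variety over $K$. We call a global one-form \emph{exact} if it is a section of the sheaf $d\cO_X$ of locally exact forms. Squaring gives an exact sequence of sheaves of abelian groups
\[
0\longrightarrow\cO_X\xrightarrow{\ a\mapsto a^2\ }\cO_X\xrightarrow{\ d\ }d\cO_X\longrightarrow0,
\]
and we denote its connecting map by
\[
\delta:H^0(X,d\cO_X)\longrightarrow H^1(X,\cO_X).
\]
Pull-back by any morphism preserves exact forms and commutes with $\delta$.

\subsection{Square roots on curves}
For a smooth projective curve $Y$, we write $\langle\ ,\ \rangle_Y$ for the Serre duality pairing between $H^0(Y,\omega_Y)$ and $H^1(Y,\cO_Y)$. Part (1) of the next lemma is classical; compare \cite{MumTheta}.

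\begin{lem}[Square roots]\label{L:root}
Let $\eta,\eta'$ be exact forms on a smooth projective curve $Y$ over $K$.
\begin{enumerate}
\item There is a unique $\sqrt{\eta\eta'}\in H^0(Y,\omega_Y)$ whose square is $\eta\eta'\in H^0(Y,\omega_Y^{\otimes2})$.
\item We have $\langle\sqrt{\eta\eta'},\delta\eta\rangle_Y=\langle\eta,\delta\eta'\rangle_Y$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $\eta\neq0$. Write $\eta=da$ and $\eta'=db$ with $a,b\in K(Y)$. Since $1,a$ is a basis of $K(Y)$ over $K(Y)^2$, we have $b=u^2+v^2a$ for some $u,v\in K(Y)$. Then $\eta'=v^2\eta$, so $\eta\eta'=(v\eta)^2$. The form $v\eta$ is regular because its square is. Uniqueness is clear in characteristic two. This proves (1).

For each closed point $P$, choose $a_P,b_P\in\cO_{Y,P}$ with $\eta=da_P$ and $\eta'=db_P$, taking $a_P=a$ and $b_P=b$ for almost all $P$. Then $a+a_P=f_P^2$ and $b+b_P=g_P^2$ with $f_P,g_P\in K(Y)$. The repartitions $(f_P)$ and $(g_P)$ represent $\delta\eta$ and $\delta\eta'$. Set $w_P=u+vf_P+g_P$. Then $w_P^2=b_P+v^2a_P$, and so
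\[
(w_P\eta)^2=b_P\,\eta^2+a_P\,\eta\eta' .
\]
It follows that $w_P\eta$ is regular at $P$. Summing residues gives
\[
0=\sum_P\Res_P(u\eta)+\sum_P\Res_P(f_P\,v\eta)+\sum_P\Res_P(g_P\,\eta).
\]
The first sum vanishes by the residue theorem. The other two are the two sides of (2).
\end{proof}

\section{Minimal cohomology classes and the Hodge bundle}\label{S:Hodge}

Let $(\cA,\lambda)$ be a principally polarized abelian scheme over a variety $T$ over $k$. Let $K$ be an algebraic closure of $k(T)$, and put $A=\cA_K$. The isomorphism $d\lambda:\Lie\cA\to\Lie\cA^\vee=\cF$ defines a perfect pairing
\begin{equation}\label{E:pairing}
\langle\ ,\ \rangle:\cE\otimes\cF\longrightarrow\cO_T .
\end{equation}
Throughout this section we assume that $A$ satisfies \eqref{E:star}. We fix a cycle $Z$ as in that condition and write $Z=\sum n_jf_{j*}[Y_j]$, where the $f_j:Y_j\to A$ are morphisms from smooth projective curves.

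\subsection{The form attached to a one-cycle}
For exact forms $\eta,\eta'$ on $A$ and $y\in H^1(A,\cO_A)$, set
\[
\Phi(\eta,\eta';y)=\sum_jn_j\Big\langle\sqrt{f_j^*\eta\cdot f_j^*\eta'},\,f_j^*y\Big\rangle_{Y_j}^2\in K .
\]
Since squaring is additive, $\Phi$ is symmetric and $K$-bilinear in $(\eta,\eta')$. It is additive in $y$, and $\Phi(\eta,\eta';cy)=c^2\Phi(\eta,\eta';y)$ for $c\in K$. By Lemma~\ref{L:Mats} we have $\sum n_j\langle f_j^*\eta,f_j^*y\rangle_{Y_j}=\langle\eta,y\rangle$. Together with Lemma~\ref{L:root}, this gives
\begin{align}
\Phi(\eta,\eta;y)&=\langle\eta,y\rangle^2,\label{E:id1}\\
\Phi(\eta,\eta';\delta\eta)&=\langle\eta,\delta\eta'\rangle^2.\label{E:id2}
\end{align}

The next proposition says that $\Phi$ has no poles, however the curves $Y_j$ degenerate.

\begin{pro}[Regularity]\label{P:regular}
Let $\cK\to\cE$ be a homomorphism of vector bundles on $T$ whose image over $K$ consists of exact forms. Then there is a finite cover $T'\to T$, with $k(T')\subseteq K$, over which $\Phi$ is induced by a homomorphism of vector bundles
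\[
\big(\Sym^2\cK\otimes\cF^{(2)}\big)_{T'}\longrightarrow\cO_{T'} .
\]
\end{pro}

\begin{proof}
Choose a basis $(\eta_a)$ of the generic fiber of $\cK$. Let $L\subseteq K$ be a finite extension of $k(T)^{1/2}$ over which the $Y_j$, the $f_j$, and the finitely many forms $\sqrt{f_j^*\eta_a\cdot f_j^*\eta_b}$ are defined. Then $\sqrt{f_j^*\eta\cdot f_j^*\eta'}$ is defined over $L$ for all rational sections $\eta,\eta'$ of $\cK$ on $T$. Let $T'$ be the normalization of $T$ in $L$. The form $\Phi$ gives the desired homomorphism at the generic point of $T'$. As $T'$ is normal, it suffices to prove regularity in codimension one.

Let $R$ be the local ring of $T'$ at a point of codimension one. Let $\eta,\eta'$ be sections of $\cK$, and $y$ a section of $\cF$, defined near the image of that point in $T$. We must show that $\Phi(\eta,\eta';y)\in R$. We do so one term at a time, and drop the index $j$.

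The ring $R$ is an excellent discrete valuation ring. Take a projective model of $Y$ over $R$, form the closure of the graph of $f$, and resolve the singularities of this surface \cite[\S8.3]{Liu}. We obtain a regular, flat, projective model $\cY$ of $Y$ over $R$ on which $f$ extends to a morphism $\cY\to\cA_R$. The morphism $\cY\to\Spec R$ is a local complete intersection. By \cite[\S6.4]{Liu}, its dualizing sheaf $\omega_{\cY/R}$ is invertible, and there are natural maps
\[
\Omega^1_{\cY/R}\longrightarrow\omega_{\cY/R},\qquad H^1(\cY,\omega_{\cY/R})\longrightarrow R,
\]
which restrict to the identity and to the trace on the generic fiber.

Thus $f^*\eta$ and $f^*\eta'$ extend to sections of $\omega_{\cY/R}$, and $f^*y$ comes from $H^1(\cY,\cO_\cY)$. The form $\sqrt{f^*\eta\cdot f^*\eta'}$ is a rational section of the line bundle $\omega_{\cY/R}$ whose square is regular. Since $\cY$ is normal, it is itself regular. Its pairing with $f^*y$ therefore lies in $R$.
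\end{proof}

\subsection{Proof of Theorem~\ref{T:obstruction}}
Replace $T$ by the cover of Proposition~\ref{P:regular}. Using \eqref{E:pairing}, we view $\Phi$ as a homomorphism $\mu:\Sym^2\cK\to\cE^{(2)}$. Identity \eqref{E:id1} says that $\mu(\eta^2)=\eta^{(2)}$. This proves (1).

For (2), compose $\mu$ with a projection to $\cE'^{(2)}$, and consider the exact sequence
\begin{equation}\label{E:sym}
0\longrightarrow\cK^{(2)}\longrightarrow\Sym^2\cK\longrightarrow\det\cK\longrightarrow0,
\end{equation}
in which $\eta\eta'$ maps to $\eta\wedge\eta'$. The composite $\Sym^2\cK\to(\cE'/\cK)^{(2)}$ kills $\cK^{(2)}$, so it factors through $\det\cK$. It is zero, because $\det\cK$ is ample and the target embeds in a trivial bundle. Hence $\mu$ takes values in $\cK^{(2)}$ and splits \eqref{E:sym}.

The kernel of $\mu$ is then a line subbundle of $\Sym^2\cK$. In a local frame $e_1,e_2$ of $\cK$, it is generated by a quadric of the form $e_1e_2+ae_1^2+be_2^2$. In characteristic two, such a quadric has two distinct zeros on every geometric fiber of $\operatorname{Proj}\Sym\cK$. Its zero scheme is thus finite \'etale of degree two over $T$. After pulling back to a component of this scheme, we obtain two disjoint sections of $\operatorname{Proj}\Sym\cK$. The corresponding invertible quotients give an isomorphism $\cK\cong L_1\oplus L_2$. \qed

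\part{Supersingular families and stable rationality}\label{P:two}

We use the contravariant Dieudonn\'e modules reviewed in \S\ref{S:Dieudonne}. Let $E$ be the elliptic curve $y^2+y=x^3$ over $k$. It is defined over $\FF_2$, and its Frobenius endomorphism $\pi$ satisfies $\pi^2=-2$. For $B=E^g$ we write $N=M(B)$, and we let $\Pi$ be the linear endomorphism of $N$ induced by $\pi$. Then
\[
FN=VN=\Pi N,\qquad \Pi^2=-2 .
\]
By Lemma~\ref{L:delta}, every global one-form on $B$ is exact. The same is therefore true of its pull-back by any morphism.

\section{Lagrangian families and the proof of Theorem~\ref{T:small}}\label{S:Lagrangian}

\subsection{Construction of the families}
We recall the construction of \cite{MB,LO} in the form that we need. Let $g$ be even. The positive definite hermitian matrix
\[
\begin{pmatrix}2&\pi\\-\pi&2\end{pmatrix}
\]
defines a polarization of degree $4$ on $E^2$, with kernel $E^2[\pi]$. Taking products, we get a polarization $\lambda_0$ on $B=E^g$ with kernel $B[\pi]\cong\alpha_2^g$. The dual of $N$ for the associated alternating form is $\Pi N$. Hence
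\[
b(u,v)=2\langle u,v\rangle\bmod2
\]
is a symplectic form on $D:=N/\Pi N=H^1(B,\cO_B)$. The operator $\tau=V^{-1}F$ is a $\sigma^2$-linear bijection of $N$. It defines an $\FF_4$-structure on $(D,b)$.

Let $H\subseteq D$ be Lagrangian. Its preimage $M\subseteq N$ is a self-dual Dieudonn\'e submodule. So $M=M(A)$ for a principally polarized quotient $A=B/G$ with $G\subseteq B[\pi]$. There are isogenies
\[
B\xrightarrow{\ \phi\ }A\xrightarrow{\ \psi\ }B,\qquad\psi\phi=\pi,
\]
where $\phi^*$ is the inclusion of $M$ in $N$, and $\psi^*=\Pi$. The Lie algebra of $G$ is the annihilator of
\[
\phi^*H^0(A,\Omega^1_A)=VM/2N=:VH\subseteq H^0(B,\Omega^1_B).
\]

Every subbundle of $\Lie B\otimes\cO_T$ is the Lie algebra of a finite flat subgroup scheme of $\alpha_2^g\times T$. Suppose then that $(H_t)_{t\in T}$ is a family of Lagrangians over a variety $T$ such that the $VH_t$ form a subbundle. By Lemma~\ref{L:descent}, we obtain a principally polarized abelian scheme $\cA\to T$ with supersingular fibers, together with isogenies $\phi$ and $\psi$. The $H_t$ form a subbundle $\cH\subseteq D\otimes\cO_T$. Since $V$ is $\sigma^{-1}$-linear, the universal such $T$ is a Lagrangian Grassmannian, which maps to $\LG(D)$ by a Frobenius morphism.

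\begin{lem}[Hodge bundles]\label{L:bundles}
In such a family:
\begin{enumerate}
\item The map $u\mapsto\eta_u:=\psi^*(\Pi u)$ identifies $(D\otimes\cO_T)/\cH\cong\cH^\vee$ with a subbundle $\cK\subseteq\cE$ of exact forms. The quotient $\cE/\cK$ is a subbundle of a trivial bundle.
\item The map $\phi^*:\cF\to D\otimes\cO_T$ has image $\cH$, and its kernel is globally generated.
\end{enumerate}
\end{lem}

\begin{proof}
As $T$ is reduced, it suffices to identify the kernels and images on fibers. If $n\in N$ lifts $u$, then $\eta_u$ is the class of $2n$ in $VM/2M$. Thus $u\mapsto\eta_u$ has kernel $H$ and image $2N/2M$. This image is the kernel of $\phi^*:VM/2M\to VN/2N$, which proves (1). The map $\phi^*:M/VM\to N/VN$ has image $H$. Its kernel is $\Pi N/VM=\psi^*H^1(B,\cO_B)$, which proves (2).
\end{proof}

\subsection{Abelian fourfolds over a surface}
For $g=4$, the variety $\LG(D)$ is a quadric threefold in its Pl\"ucker embedding.

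\begin{pro}\label{P:four}
Let $g=4$, let $S\subseteq\LG(D)$ be an integral surface of degree greater than two, and let $T$ be its reduced preimage in the base of the universal family. Then the geometric generic fiber of $\cA\to T$ does not satisfy \eqref{E:star}.
\end{pro}

\begin{proof}
Suppose that it does. The line bundle $\det\cH^\vee$ is ample, so Theorem~\ref{T:obstruction}(2) applies with $\cE'=\cE$, by Lemma~\ref{L:bundles}. On a finite cover $T'$ we thus have $\cH=L_1^{-1}\oplus L_2^{-1}$. The summands define morphisms $p_1,p_2$ from $T'$ to the projective space of lines in $D$, with $p_i^*\cO(1)=L_i$.

The sequence $0\to\cH\to D\otimes\cO\to\cH^\vee\to0$ gives $L_1^2+L_2^2=0$. Both terms are nonnegative, so both vanish, and the images $C_i=p_i(T')$ have dimension at most one. The map $(p_1,p_2):T'\to C_1\times C_2$ has finite fibers, since $p_1(t)$ and $p_2(t)$ span $H_t$. Hence the $C_i$ are curves and this map is surjective.

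It follows that the linear spans $D_1,D_2\subseteq D$ of $C_1,C_2$ are orthogonal. Each has dimension at least two, so $\dim D_1=2$. Every plane parameterized by $S$ meets $D_1$ nontrivially. Thus $S$ lies in a hyperplane section of the quadric $\LG(D)$, contrary to the assumption on its degree.
\end{proof}

\subsection{Abelian eightfolds over a line}
Now let $g=8$, and choose a $\tau$-stable Lagrangian $D'\subseteq D$. Choose $v\in D'$ whose coordinates in a $\tau$-fixed basis are linearly independent over $\FF_4$. By Moore's determinant, $v,\tau v,\tau^2v,\tau^3v$ is a basis of $D'$. Put $e_0=v$, $e_1=\tau^2v$ and $P=ke_0\oplus ke_1$, so that
\[
D'=P\oplus\tau P .
\]
In a Lagrangian complement to $D'$, let $f_0,f_1$ be the vectors orthogonal to $P$ with $b(\tau e_i,f_j)$ equal to $1$ for $i=j$ and to $0$ otherwise. For $t\in\PP^1$, the subspace
\begin{equation}\label{E:Ht}
H_t=P\oplus k(\tau e_0+t^4\tau e_1)\oplus k(t^4f_0+f_1)
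\end{equation}
is Lagrangian. The spaces $VH_t$ form a subbundle, since they are spanned by $VP$, $V\tau e_0+t^2V\tau e_1$ and $t^2Vf_0+Vf_1$. We obtain a family $\cA\to\PP^1$ with
\begin{equation}\label{E:splitH}
\cH=(P\otimes\cO)\oplus\cO(-4)^{\oplus2}.
\end{equation}

\begin{pro}\label{P:eight}
The geometric generic fiber of $\cA\to\PP^1$ does not satisfy \eqref{E:star}.
\end{pro}

\begin{proof}
We first construct an exact form with a pole of order at most two. A globally generated bundle on $\PP^1$ has no $H^1$. By Lemma~\ref{L:bundles}(2), the constant sections $e_0,e_1$ of $\cH$ therefore lift to global sections $y_0,y_1$ of $\cF$. Let $\xi_i$ be the image of $y_i^{(2)}$ under the Frobenius map from $\cF^{(2)}$ to relative de Rham cohomology (\S\ref{S:Dieudonne}).

Now work over $K=\overline{k(t)}$, extending scalars in $N$ and $D$. Let $M\subseteq N$ be the Dieudonn\'e module of $A=\cA_K$, and let $m\in M$ lift $y_0+ty_1\in M/VM$. The image of $\tau m$ in $D$ is
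\[
w:=\tau(e_0+te_1)=\tau e_0+t^4\tau e_1 .
\]
This lies in $H_t$ by \eqref{E:Ht}. Hence $\tau m\in M$, and $Fm=V\tau m\in VM$. By Lemma~\ref{L:delta}, the class
\[
\eta:=Fm\bmod2M=\xi_0+t^2\xi_1
\]
is an exact form on $A$, with $\delta\eta=y_0+ty_1$. As $\cE$ is a subbundle of de Rham cohomology, $\eta$ defines a homomorphism $\cO(-2)\to\cE$ on $\PP^1$.

Let $u\in D$, with lift $n\in N$. Then $Vn\in M$, and $\eta_u$ is the class of $2n=F(Vn)$. So $\delta\eta_u$ is the class of $Vn$, again by Lemma~\ref{L:delta}. From $\langle V\tau m,Vn\rangle^\sigma=2\langle\tau m,n\rangle$ we get
\begin{equation}\label{E:w}
\langle\eta,\delta\eta_u\rangle^2=b(w,u).
\end{equation}

Suppose now that $A$ satisfies \eqref{E:star}. Apply Proposition~\ref{P:regular} to the homomorphism
\[
\cO(-2)\oplus(D\otimes\cO)/\cH\longrightarrow\cE
\]
given by $\eta$ and by $u\mapsto\eta_u$. The form $b$ identifies the dual of $(D\otimes\cO)/\cH$ with $\cH$. So on some finite cover $T'$ of $\PP^1$ there are global sections $s_0,s_1$ of the pull-back of $\cH(2)$ such that, over $K$,
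\[
\Phi(\eta,\eta_u;y_i)=b(s_i,u)\quad\text{for all }u .
\]
The pull-back of $\cO(-2)$ to $T'$ has no nonzero sections. By \eqref{E:splitH}, both $s_i$ therefore lie in $P\otimes K$. On the other hand, \eqref{E:id2} and \eqref{E:w} give
\[
b(s_0+t^2s_1,u)=\Phi(\eta,\eta_u;\delta\eta)=\langle\eta,\delta\eta_u\rangle^2=b(w,u)
\]
for all $u$. Thus $w=s_0+t^2s_1$ lies in $P\otimes K$. This is impossible, since $w$ is a nonzero element of $\tau P\otimes K$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:small}}
Propositions~\ref{P:eight} and~\ref{P:four} give supersingular examples of dimensions $8$ and $4$, over algebraically closed fields of transcendence degrees $1$ and $2$ over $\FF_2$. Taking products with powers of $E$ and using Lemma~\ref{L:spec}(1) and (3) proves the theorem in characteristic two. In characteristic zero, apply Lemma~\ref{L:lift} to the moduli stack of principally polarized abelian varieties of dimension $g$, which is smooth over $\ZZ$. \qed

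\section{Cyclic cubic threefolds and the proof of Theorem~\ref{T:cyclic}}\label{S:cyclic}

\subsection{The period map}
Let $\cM(4,1)$ be the Deligne--Mumford stack over $\ZZ[\zeta]$ of triples $(A,\lambda,\iota)$. Here $(A,\lambda)$ is a principally polarized abelian scheme of relative dimension five, and $\iota$ is an action of $\ZZ[\zeta]$ on which the Rosati involution induces complex conjugation. We require $\iota(\zeta)$ to have characteristic polynomial $(x-\zeta)^4(x-\zeta^2)$ on $\Lie A$. This stack is smooth over $\ZZ[\zeta,1/3]$ \cite[\S2]{KR2}, and in particular over $O$.

\begin{teo}[Allcock--Carlson--Toledo \cite{ACT}; see {\cite[Thm.~5.1 and \S9]{KR1}}]\label{T:ACT}
The assignment $\{f=0\}\mapsto J(X_f)$ is an open embedding of the coarse moduli space of smooth cubic surfaces in the coarse moduli space of $\cM(4,1)_\CC$. Its image is the complement of a divisor, and the embedding is defined over $\QQ(\zeta)$.
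\end{teo}

\subsection{A supersingular family over the Fano surface}
The following construction parallels the one made for odd primes in \cite{VW}. We give the details, since we need the prime $2$ and a description of the Hodge bundle.

The curve $E$ has an automorphism of order three, which multiplies $x$ by a cube root of unity. This gives an action of $\ZZ[\zeta]$ on $E$, and we make $k$ a $\ZZ[\zeta]$-algebra through the action on $\Lie E$. Let $B=E^5$ with the diagonal action, and let $\lambda_0$ be twice the product polarization, so that $\ker\lambda_0=B[2]$.

The action of $\zeta$ splits $N$ into two eigenspaces $N_0$ and $N_1$. They are isotropic, and they are exchanged by $F$ and by $V$. Write $\overline N_i=N_i/2N_i$, and choose the labels so that $H^0(B,\Omega_B^1)=\overline N_1$. Then
\begin{equation}\label{E:FV}
FN_0=VN_0=N_1,\qquad FN_1=VN_1=2N_0 .
\end{equation}
The product polarization puts $\overline N_0$ and $\overline N_1$ in perfect duality. The form $\beta(u,v)=\langle u,Fv\rangle$ on $\overline N_0$ is an orthogonal sum of five nonzero forms of rank one. In suitable coordinates it is therefore
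\[
\beta(u,v)=\sum_{i=1}^5u_iv_i^2 .
\]
Expanding $\beta(au+cv,au+cv)$ in $a$ and $c$ shows that a plane $U\subseteq\overline N_0$ satisfies $\beta(U,U)=0$ exactly when it defines a line on the Fermat cubic threefold $\sum u_i^3=0$. Let $S\subseteq\Gr(2,\overline N_0)$ be the Fano scheme of these lines. (See \cite{Cheng} for a detailed study of $S$.) Let $c_1,c_2$ be the Chern classes of the dual of the tautological subbundle.

\begin{lem}[Chern numbers]\label{L:Chern}
The scheme $S$ is a smooth irreducible surface, and $(c_1^2-2c_2)\cdot S=-9$.
\end{lem}

\begin{proof}
The first assertion holds for every smooth cubic threefold in every characteristic \cite{AK}. The class of $S$ is the top Chern class of the third symmetric power of the dual tautological bundle, namely $9c_2(2c_1^2+c_2)$. On $\Gr(2,5)$ we have $c_1^4c_2=2$ and $c_1^2c_2^2=c_2^3=1$. Hence $c_1^2\cdot S=45$ and $c_2\cdot S=27$.
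\end{proof}

\begin{pro}\label{P:family}
There are a projective surface $T$, a finite bijective morphism $T\to S$, and an object $\cA$ of $\cM(4,1)(T)$ with the following properties. The eigenbundle $\cE_1\subseteq\cE$ of rank four contains a subbundle $\cK$ of exact forms, isomorphic to the pull-back of the dual tautological bundle. The quotient $\cE_1/\cK$ is a subbundle of a trivial bundle.
\end{pro}

\begin{proof}
Consider the subgroup schemes $G\subseteq B[2]$ of order $2^5$ that are stable under $\ZZ[\zeta]$ and isotropic for $\lambda_0$. They are parameterized by a closed subscheme of the Hilbert scheme of $B[2]$. Let $\widetilde T$ be this projective scheme with its reduced structure. By Lemma~\ref{L:descent}, the quotient $\cA=B_{\widetilde T}/G$ is principally polarized. It inherits an action of $\ZZ[\zeta]$, on which the Rosati involution is complex conjugation. There are equivariant isogenies
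\[
B_{\widetilde T}\xrightarrow{\ \phi\ }\cA\xrightarrow{\ \psi\ }B_{\widetilde T},\qquad\psi\phi=2 .
\]
We decompose $\cE=\cE_0\oplus\cE_1$ as we did $N$.

A $k$-point of $\widetilde T$ corresponds to a Dieudonn\'e module $M=M_0\oplus M_1$ with $2N\subseteq M\subseteq N$, such that $M/2N$ is Lagrangian in $N/2N$. Thus
\[
M_0/2N_0=U,\qquad M_1/2N_1=U^\perp
\]
for a subspace $U\subseteq\overline N_0$. By \eqref{E:FV}, stability under $F$ and $V$ means that $FU$ and $VU$ lie in $U^\perp$. Each of these two conditions is equivalent to $\beta(U,U)=0$.

Put $d=\dim U$. In $N_1$, the submodule $VM_0$ has colength $5-d$, and $2M_1$ has colength $5+d$. So the fiber $VM_0/2M_1$ of $\cE_1$ has dimension $2d$. Let $T\subseteq\widetilde T$ be the open and closed subscheme on which $\cE_1$ has rank four. Then $\cA_T$ is an object of $\cM(4,1)(T)$, and $M\mapsto U$ is a bijection from $T(k)$ to $S(k)$.

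On $T$, consider the complex
\[
\overline N_1\otimes\cO_T\xrightarrow{\ \psi^*\ }\cE_1\xrightarrow{\ \phi^*\ }\overline N_1\otimes\cO_T .
\]
Its fiber at a $k$-point is $N_1/2N_1\to VM_0/2M_1\to N_1/2N_1$, where the first map is multiplication by $2$ and the second is induced by inclusion. The first map has kernel $U^\perp$, and the second has image $VU$. Both therefore have constant rank two, and the complex is exact in the middle.

Since $T$ is reduced, the image $\cK$ of $\psi^*$ is a subbundle, and $\cE_1/\cK$ is a subbundle of $\overline N_1\otimes\cO_T$. The forms in $\cK$ are pulled back from $B$, so they are exact. Finally, the surjection $\overline N_1\otimes\cO_T\to\cK$ has fibers $\overline N_1\to\overline N_1/U^\perp=U^\vee$. It defines a morphism $T\to\Gr(2,\overline N_0)$ that induces the bijection $T(k)\to S(k)$ above. This morphism factors through $S$ and is finite, so $T$ is an irreducible surface.
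\end{proof}

\begin{pro}\label{P:five}
The geometric generic fiber of $\cA\to T$ does not satisfy \eqref{E:star}.
\end{pro}

\begin{proof}
Suppose that it does. The line bundle $\det\cK$ is the pull-back of the Pl\"ucker bundle by a finite morphism, so it is ample. By Theorem~\ref{T:obstruction}(2) with $\cE'=\cE_1$, we have $\cK\cong L_1\oplus L_2$ on a finite cover $T'$. The $L_i$ are globally generated because $\cK$ is. Lemma~\ref{L:Chern} now gives
\[
0\leq L_1^2+L_2^2=c_1(\cK)^2-2c_2(\cK)=-9\deg(T'/S),
\]
which is absurd.
\end{proof}

\subsection{Proof of Theorem~\ref{T:cyclic}}
By Proposition~\ref{P:five}, condition \eqref{E:star} fails at a point of $\cM(4,1)$ with values in an algebraically closed field of transcendence degree two over $\FF_2$. Let $\cU\subseteq\cM(4,1)_{\QQ(\zeta)}$ be the dense open substack lying over the image of the embedding in Theorem~\ref{T:ACT}. Let $L\subseteq\CC$ be algebraically closed of transcendence degree two over $\QQ$. By Lemma~\ref{L:lift}, condition \eqref{E:star} fails at some $L$-point of $\cU$. By Theorem~\ref{T:ACT}, this point corresponds to a smooth cubic surface $\{f=0\}$ over $L$. By Lemma~\ref{L:spec}(1), no odd multiple of the minimal class is algebraic on the complex abelian variety $J(X_f)$.

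The space of smooth complex cubic forms in four variables is irreducible. By Lemma~\ref{L:spec}(4), the forms for which $J(X_f)$ satisfies \eqref{E:star} make up a countable union of closed subvarieties. The example just found shows that each of them is a proper subvariety. Hence \eqref{E:star} fails for very general $f$.

Whenever \eqref{E:star} fails for $J(X_f)$, the threefold $X_f$ has no integral decomposition of the diagonal, by Voisin's criterion \cite[Thm.~1.7]{Voisin}. It is therefore neither stably rational nor retract rational. \qed

\begin{rem}[Unirational parametrizations]
Every smooth complex cubic threefold has a unirational parametrization of degree two, and parametrizations of coprime degrees yield a decomposition of the diagonal (see \cite{CT}). For the threefolds of Theorem~\ref{T:cyclic}, every dominant rational map $\PP^3\dashrightarrow X_f$ thus has even degree.
\end{rem}

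\appendix

\section{Polarizations and Dieudonn\'e modules}

Here $K$ is an algebraically closed field of characteristic two.

\subsection{The homomorphism attached to a one-cycle}
The construction in the following proof is classical; see \cite{Mats}.

\begin{lem}\label{L:Mats}
Let $(A,\lambda)$ be a principally polarized abelian variety over $K$. Let $f_j:Y_j\to A$ be morphisms from smooth projective curves such that $\sum n_jf_{j*}[Y_j]=m\gamma_A$ with $m$ odd. Then
\[
\sum_jn_j\langle f_j^*\eta,f_j^*y\rangle_{Y_j}=\langle\eta,y\rangle
\]
for all $\eta\in H^0(A,\Omega_A^1)$ and $y\in H^1(A,\cO_A)$, where the right side is the pairing \eqref{E:pairing}.
\end{lem}

\begin{proof}
Let $\alpha_j$ be the composite $A^\vee\to\operatorname{Pic}^0(Y_j)=\operatorname{Alb}(Y_j)\to A$ induced by $f_j$, and put $\alpha=\sum n_j\alpha_j$. Up to a universal sign, the identification $\operatorname{Pic}^0(Y_j)=\operatorname{Alb}(Y_j)$ is Poincar\'e duality on Tate modules and Serre duality on Lie algebras. Thus $T_\ell\alpha$ corresponds, up to sign, to the pairing $(u,v)\mapsto m\gamma_A\cup u\cup v$ on $H^1(A,\QQ_\ell)$. In a symplectic basis one sees that the pairing defined by $\gamma_A$ corresponds to $\pm T_\ell\lambda^{-1}$. Hence $\alpha=\pm m\lambda^{-1}$, and since $m$ is odd, $d\alpha=d\lambda^{-1}$. The two sides of the asserted identity are $\eta(d\alpha(y))$ and $\eta(d\lambda^{-1}(y))$.
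\end{proof}

\subsection{Dieudonn\'e modules}\label{S:Dieudonne}
We refer to \cite{Oda}, \cite[\S5.1]{BBM} and \cite{LO} for the following facts. For an abelian variety $A$ over $K$, let $M=M(A)$ be its first crystalline cohomology group. This is a module over the Witt vectors of $K$, whose Frobenius we denote by $\sigma$. It carries a $\sigma$-linear operator $F$ and a $\sigma^{-1}$-linear operator $V$, with $FV=VF=2$. There are functorial identifications
\[
H^1_{\mathrm{dR}}(A)=M/2M,\qquad H^0(A,\Omega_A^1)=VM/2M,\qquad H^1(A,\cO_A)=M/VM .
\]
The assignment $G\mapsto M(A/G)$ is a bijection from subgroup schemes of order $2^r$ to submodules of colength $r$ that are stable under $F$ and $V$.

A polarization $\lambda_0$ whose degree is a power of $2$ gives a nondegenerate alternating form on $M[1/2]$, with $\langle Fu,v\rangle=\langle u,Vv\rangle^\sigma$. The dual of $M$ for this form is $M(A/\ker\lambda_0)$. The polarization descends to a principal polarization on $A/G$ exactly when $M(A/G)$ is self-dual. In that case the reduction of the form modulo $2$ induces the pairing \eqref{E:pairing} on $A/G$.

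Suppose that a class in $H^1_{\mathrm{dR}}(A)$ has image in $H^1(A,\cO_A)$ represented by a \v Cech cocycle $(f_{ij})$. Then $F$ sends it to the class of the \v Cech--de Rham cocycle $((f_{ij}^2),0)$. For an abelian scheme $\cA\to T$, the same formula defines a homomorphism of vector bundles $\cF^{(2)}\to H^1_{\mathrm{dR}}(\cA/T)$.

\begin{lem}\label{L:delta}
If $m\in M$ satisfies $Fm\in VM$, then $\eta=Fm\bmod2M$ is an exact form, and $\delta\eta=m\bmod VM$.
\end{lem}

\begin{proof}
Let $(f_{ij})$ represent $m\bmod VM$ on an affine cover. The hypothesis says that $f_{ij}^2=a_i+a_j$ for some regular functions $a_i$. Then $((f_{ij}^2),0)$ is cohomologous to the global form given locally by $da_i$. By definition, $\delta$ sends this form to the class of $(f_{ij})$.
\end{proof}

\subsection{Descent of polarizations in families}

\begin{lem}\label{L:descent}
Let $(B,\lambda_0)$ be a polarized abelian variety over $k$, and let $T$ be a reduced scheme of finite type over $k$. Let $G\subseteq(\ker\lambda_0)_T$ be a finite flat subgroup scheme. If $\lambda_0$ descends to a principal polarization on $B/G_t$ for every $t\in T(k)$, then it descends to a principal polarization on $B_T/G$.
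\end{lem}

\begin{proof}
The commutator pairing on $\ker\lambda_0$ gives a homomorphism from $G$ to its Cartier dual, and $\lambda_0$ descends exactly when this homomorphism is zero (compare \cite[\S23]{MumAV}). It is given by a map of locally free $\cO_T$-algebras, and it is zero on each closed fiber. Since $T$ is reduced, it is zero. The descended homomorphism is a principal polarization, as this can be checked on fibers.
\end{proof}

\end{document}
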